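\documentclass[12pt,leqno]{amsart}

\usepackage{amssymb}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fM}{\mathfrak M}
\newcommand{\ft}{\mathfrak t}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\R}{\mathrm R}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\Db}{\mathsf D^{\mathrm b}_{\mathrm{coh}}}
\newcommand{\sHom}{\mathcal H\mathit{om}}
\newcommand{\sExt}{\mathcal E\mathit{xt}}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Proj}{Proj}
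\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\newtheorem{Remark}[Lemma]{Remark}

\begin{document}

\title[Sharp's conjecture for schemes]
{Sharp's conjecture for schemes and coherent algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A noetherian scheme $X$ is shown to have a dualizing complex exactly
when it is a closed subscheme of a finite dimensional Gorenstein
scheme. That scheme can be taken projective over $X$, with $X$ as a
section. Likewise, every module-finite noncommutative algebra over a
ring with a dualizing complex is a retract of a Gorenstein algebra.

The main step produces Cohen--Macaulay Rees algebras of ideal sheaves
which cut out precisely the non-Cohen--Macaulay locus.
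\end{abstract}

\maketitle

Let $X$ be a noetherian scheme. We prove in theorem \ref{thm:Gor} and
corollary \ref{cor:Sharp} that $X$ has a dualizing complex exactly
when it is a closed subscheme of a Gorenstein scheme $G$ of finite
Krull dimension. One can make $X$ a section of a projective morphism
$g\colon G\to X$ with $\R g_*\cO_G=\cO_X$, and recover a prescribed
dualizing complex as a shift of $\R\sHom_G(\cO_X,\cO_G)$. In short,
all dualizing complexes come from Gorenstein schemes.

For affine $X$, the existence of an embedding was conjectured by Sharp
\cite{Sharp} and proved by Kawasaki \cite{Kaw02}, whose Gorenstein
rings depend on choices that do not glue. J\o rgensen \cite{Jor}
obtained a Gorenstein DGA instead, the trivial extension by the
dualizing complex. This construction does glue, but it can give an
ordinary ring only in the Cohen--Macaulay case. Our theorem appears to
be new even for complete complex varieties, which need not embed in
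any regular scheme; see remark \ref{rmk:scope}.

The proof works for sheaves of noncommutative algebras too. Corollary
\ref{cor:Noether} is the resulting form of Sharp's conjecture for
module-finite algebras, and theorem \ref{thm:CM} characterizes the
closed subschemes of Cohen--Macaulay schemes.

Everything rests on theorem \ref{thm:Rees}. It gives an ideal sheaf
whose Rees algebra is Cohen--Macaulay and whose zero set is precisely
the non-Cohen--Macaulay locus. We start from the Macaulayfication of
\v{C}esnavi\v{c}ius, recalled in theorem \ref{thm:Ces}, and remove its
higher cohomology by passing to subsheaves of the structure sheaf.
Beilinson's resolution of the diagonal lets us do so without losing
depth.

\section{Definitions}
\label{sec:definitions}

Schemes are noetherian and complexes are indexed cohomologically. A
{\em coherent algebra} on $X$ is a sheaf of associative unital
$\cO_X$-algebras, with $\cO_X$ acting centrally, which is coherent as
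a module. It need not be commutative. A coherent sheaf $\cM$ is {\em
maximal Cohen--Macaulay} (MCM) at $x$ if
$\depth\cM_x\geq\dim\cO_{X,x}$; the zero module has infinite depth.

If $\cF$ is coherent on a projective scheme over a local ring, then
$\depth\cF$ denotes the least of its depths at closed points. Direct
image along a finite morphism changes neither this number nor the
cohomology of $\cF$.

\begin{Definition}[Dualizing complexes]
An object $D$ of $\Db(X)$ is {\em dualizing} if it has finite
injective dimension and $\cO_X\to\R\sHom_X(D,D)$ is an isomorphism.
\end{Definition}

We use the following facts from \cite[ch.\ V]{RD}. The functor $f^!$
preserves dualizing complexes when $f$ is projective, and for a closed
immersion $s\colon X\to G$ it is $s^!=\R\sHom_G(\cO_X,-)$. The sheaf
$\cO_G$ is dualizing exactly when $G$ is Gorenstein of finite
dimension. On a connected Cohen--Macaulay scheme, a dualizing complex
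is a shift of an MCM sheaf $\omega$. In that case $\sHom(-,\omega)$ is
a duality on MCM sheaves, and the higher $\sExt(-,\omega)$ vanish on
them.

\begin{Definition}[CM-excellent schemes]
Following \cite[def.\ 1.2]{Ces}, the scheme $X$ is {\em CM-excellent}
if it is universally catenary, its local rings have Cohen--Macaulay
formal fibres, and each integral closed subscheme has a non-empty
Cohen--Macaulay open subscheme.

A {\em codimension function} is a map $\delta\colon X\to\ZZ$ with
$\delta(y)=\delta(x)+1$ whenever $y$ is an immediate specialization of
$x$.
\end{Definition}

CM-excellence passes to schemes of finite type and to their
localizations, and it makes the Cohen--Macaulay locus of each coherent
sheaf open \cite[1.5 and 2.8]{Ces}. A scheme with a dualizing complex
is CM-excellent and has a codimension function \cite[secs.\ V.7 and
V.10]{RD}. If $X$ is universally catenary with codimension function
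$\delta$, and $f\colon Y\to X$ is of finite type, then the dimension
formula shows that
\begin{equation}
\label{equ:delta}
  \delta_Y(y)=\delta(f(y))-\trdeg\bigl(k(y)/k(f(y))\bigr)
\end{equation}
is a codimension function on $Y$.

The one deep result we quote is the following case of \cite[thm.\
5.3]{Ces}. The strict transform of $\cM$ on the blow-up of an ideal
$\cC$ is the sheaf associated to $\bigoplus_n\cC^n\cM$.

\begin{Theorem}[\v{C}esnavi\v{c}ius]
\label{thm:Ces}
Let $Y$ be CM-excellent and locally equidimensional, and let $\cM$ be
a coherent sheaf whose support is all of $Y$. There is a coherent
ideal $\cC$, equal to $\cO_Y$ wherever $Y$ and $\cM$ are both
Cohen--Macaulay, such that the blow-up of $\cC$ and the strict
transform of $\cM$ are Cohen--Macaulay.
\end{Theorem}

\begin{Definition}[Unmixed algebras]
\label{def:unmixed}
Let $\Lambda$ be a coherent algebra on $X$. Then $(X,\Lambda)$ is {\em
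unmixed} if $X$ is CM-excellent and locally equidimensional, and each
associated point of $\cO_X\oplus\Lambda$ is a generic point of $X$. We
write $U_0$ for the open set where $\cO_X\oplus\Lambda$ is MCM.
\end{Definition}

Note that $U_0$ contains all $x$ with $\dim\cO_{X,x}\leq1$. A reader
who is only interested in schemes may take $\Lambda=\cO_X$ throughout,
and $I=J$ in the next definition.

\begin{Definition}[Good pairs]
\label{def:pairs}
Let $(X,\Lambda)$ be unmixed. A {\em pair} $(J,I)$ consists of a
coherent ideal $J\subseteq\cO_X$ and a coherent two-sided ideal
$I\subseteq\Lambda$ with
\[
  J|_{U_0}=\cO_{U_0},\qquad J\Lambda\subseteq I,\qquad I^2=JI.
\]
The Rees algebra $\cR(I)=\bigoplus_{n\geq0}I^n$ is then finite over
$\cR(J)$, so it defines a coherent algebra $\cA$ on the blow-up
\[
  \pi\colon Y=\Proj\cR(J)\longrightarrow X.
\]
Call $(Y,\cA)$ the {\em model} of the pair, and put $\cL=J\cO_Y$. The
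pair is {\em good at $x$} if $\cO_Y\oplus\cA$ is MCM at all points of
$\pi^{-1}(x)$ and
\[
  \cO_X\longrightarrow\R\pi_*\cO_Y,\qquad
  \Lambda\longrightarrow\R\pi_*\cA
\]
are isomorphisms at $x$.
\end{Definition}

On the chart of $Y$ given by a local section $u$ of $J$, the algebra
$\cA$ is $\Lambda[I/u]\subseteq\Lambda[1/u]$. With this description
the following observations are immediate; for the equidimensionality
in (a), see \cite[lem.\ 2.3]{Ces}.

\begin{enumerate}
\item[(a)] The model is unmixed. If $X$ is local of dimension $d$,
then the dimension formula gives $\dim\cO_{Y,y}=d$ at each closed
point $y$.

\item[(b)] Goodness at $x$ depends only on $(J_x,I_x)$. Since $\pi$ is
proper, the points where a pair is good form an open set. It contains
$U_0$.

\item[(c)] For $e\geq1$, the pair $(J^e,I^e)$ has the same model as
$(J,I)$.

\item[(d)] If $K\subseteq\cO_X$ is a coherent ideal which is trivial
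on $U_0$, then $(KJ,KI)$ is a pair. Its model is the blow-up of
$K\cO_Y$ with the strict transform of $\cA$.
\end{enumerate}

\begin{Definition}[Envelopes]
Let $\Lambda$ be a coherent algebra on $X$. An {\em envelope} $(G,\Xi)$
of $(X,\Lambda)$ consists of a projective morphism $g\colon G\to X$
with a section $s$, a coherent algebra $\Xi$ on $G$, and algebra
homomorphisms $\Lambda\to g_*\Xi$ and $\Xi\to s_*\Lambda$, such that:
\begin{enumerate}
\item The composite $\Lambda\to g_*\Xi\to\Lambda$ is the identity.
\item The maps $\cO_X\to\R g_*\cO_G$ and $\Lambda\to\R g_*\Xi$ are
isomorphisms.
\end{enumerate}
\end{Definition}

In particular $s$ is a closed immersion and $\Xi\to s_*\Lambda$ is
surjective. An envelope of an envelope is an envelope.

\begin{Definition}[Symmetric algebras]
A coherent algebra $\Xi$ on a Gorenstein scheme $G$ is {\em symmetric}
if it is MCM and $\sHom_G(\Xi,\cO_G)\cong\Xi$ as $\Xi$-bimodules.
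\end{Definition}

\section{Results}
\label{sec:results}

In the first four lemmas, $(A,\fm)$ is a commutative noetherian local
ring. The first lemma is a standard vanishing statement.

\begin{Lemma}
\label{lem:vanishing}
Let $\cF$ be coherent on $\PP^l_A$ with $\depth\cF\geq t$. Then
$H^p_{\fm}(\RG(\cF(-n)))=0$ for $p<t$ and $n\gg0$.
\end{Lemma}

\begin{proof}
Completing $A$ changes neither these modules nor the depth. By Cohen's
theorem we can then assume that $A$ is regular, say of dimension $q$.
Local duality and Serre duality identify the Matlis dual of the module
in question with $\Ext^{q+l-p}(\cF,\cO(n-l-1))$. For $n\gg0$ this is
$H^0(\sExt^{q+l-p}(\cF,\cO)(n-l-1))$. It vanishes for $p<t$, because
the stalks of $\cF$ have projective dimension at most $q+l-t$.
\end{proof}

Let $P=\PP^r_A$ with $r\geq1$, and let $\varphi_N\colon P\to P$ be the
finite morphism which raises the coordinates to the $N$th power. The
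next lemma realizes truncations of cohomology by subsheaves.

\begin{Lemma}
\label{lem:truncate}
Let $\cB$ be a coherent sheaf on $P$ which is killed by a power of
$\fm$ and has $\depth\cB\geq r$. For $N\gg0$, the sheaf
$\cF=\varphi_{N*}\cB$ has the following properties.
\begin{enumerate}
\item Let $1\leq i\leq r$, and let $\cH$ be the image of the
evaluation map $H^0(\cF(i))\otimes_A\cO(-i)\to\cF$. Then
$\depth\cF/\cH\geq r$. The map $H^p(\cH)\to H^p(\cF)$ is bijective for
$p<i$, and $H^p(\cH)=0$ for $p\geq i$.

\item For each submodule $W\subseteq H^0(\cF)$, the map
$W\otimes_A\cO\to\cF$ is injective and its cokernel has depth at least
$r$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The modules $H^p(\cF(j))=H^p(\cB(Nj))$ have finite length. By Serre
vanishing and lemma \ref{lem:vanishing}, for $N\gg0$ the complex
$\RG(\cF(j))$ is concentrated in degree $0$ for all $j>0$, and in
degree $r$ for all $j<0$. Put $C=\RG(\cF)$.

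Fix $i$ with $0\leq i\leq r$. The diagonal of $P\times_AP$ has a
Koszul resolution with $\cO(-t)\boxtimes\Omega^t(t)$ in degree $-t$,
for $0\leq t\leq r$ \cite{Bei}. Apply its brutal truncations, as
integral kernels, to $\cF(i)$, and twist the results by $\cO(-i)$.
This gives morphisms
\[
  G_0=F_0\longrightarrow F_1\longrightarrow\cdots
  \longrightarrow F_r\cong\cF
\]
in the derived category. Their composite is evaluation, and the cone
of $F_{t-1}\to F_t$ is $G_t$, where
\[
  G_t=\RG(\cF(i-t))\otimes_A\Omega^t(t-i)[t].
\]
Thus $G_t$ is concentrated in degree $-t$ if $t<i$, and in degree
$r-t$ if $t>i$, while $G_i=C\otimes_A\Omega^i[i]$. Bott's formulas
give
\begin{equation}
\label{equ:Bott}
  \RG(\Omega^t(t-i))=0\ \text{ for }t\neq i,\qquad
  \RG(\Omega^i[i])\cong A.
\end{equation}

Call a complex {\em positive} if it is an iterated extension of
complexes $V\otimes_A\cE[-a]$, with $V$ of finite length, $\cE$ locally
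free of finite rank, and $a\geq0$. A positive complex has no
cohomology sheaves in negative degrees. Its local cohomology at a
closed point vanishes in degrees below $r$, since $V\otimes_A\cE$ is
filtered by vector bundles on the closed fibre. The $G_t$ with $t>i$
are positive.

(1) Define $H$ and $Q$ by distinguished triangles
\[
  H\longrightarrow F_i\longrightarrow
  (\tau^{\geq i}C)\otimes_A\Omega^i[i]\longrightarrow,
  \qquad
  H\longrightarrow\cF\longrightarrow Q\longrightarrow.
\]
By the octahedral axiom, $H$ is an iterated extension of
$G_0,\dots,G_{i-1}$ and $(\tau^{<i}C)\otimes_A\Omega^i[i]$. Here $G_0$
is a sheaf and the other pieces lie in negative degrees. Similarly,
$Q$ is an iterated extension of
$(\tau^{\geq i}C)\otimes_A\Omega^i[i]$ and $G_{i+1},\dots,G_r$, so it
is positive.

As $H$ lies in degrees $\leq0$ and $Q$ in degrees $\geq0$, the second
triangle is a short exact sequence of sheaves. The map $G_0\to H$ is
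surjective, so $H=\cH$ and $Q=\cF/\cH$. Positivity gives
$\depth Q\geq r$. Finally, \eqref{equ:Bott} gives
$\RG(H)\cong\tau^{<i}C$ and $\RG(Q)\cong\tau^{\geq i}C$, and the long
exact cohomology sequence finishes the proof.

(2) Take $i=0$. The cone of $W\to C$ lies in degrees $\geq0$, so the
cone of $W\otimes_A\cO\to G_0$ is positive. Hence so is the cone of
$W\otimes_A\cO\to\cF$, which proves both assertions.
\end{proof}

\begin{Lemma}
\label{lem:pinch}
Let $\cA$ be a coherent algebra on $P$ with $\depth\fm^n\cA\geq r+1$
for all $n\geq0$. Let $\Lambda\subseteq H^0(\cA)$ be an
$A$-subalgebra. Suppose that $H^0(\cA)/\Lambda$ and the $H^p(\cA)$
with $p>0$ have finite length, and let $n_0\geq0$.

After replacing $\cA$ by $\varphi_{N*}\cA$ for a suitable $N$, there is
a coherent subalgebra $\cA'\subseteq\cA$ with
\[
  \depth\cA'\geq r+1,\qquad \RG(\cA')=\Lambda,
\]
and with
$\fm^m\cA\subseteq\cA'\subseteq\cO_P\Lambda+\fm^{n_0}\cA$ for some $m$.
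\end{Lemma}

\begin{proof}
For each $p$, the graded module $\bigoplus_nH^p(\fm^n\cA)$ is finitely
generated over $\bigoplus_n\fm^n$ \cite[3.3.2]{EGA3}. Hence there is
$n_1$ such that, for all $p$, all $n\geq n_1$ and all $c\geq0$, the
image of
\begin{equation}
\label{equ:transition}
  H^p(\fm^{n+c}\cA)\longrightarrow H^p(\fm^n\cA)
\end{equation}
is $\fm^cH^p(\fm^n\cA)$. For $p>0$ the modules $H^p(\fm^n\cA)$ have
finite length, because $\fm^n\cA=\cA$ off the closed fibre. By finite
generation a single power $\fm^c$ kills all of them, and we can also
assume $\fm^cH^0(\cA)\subseteq\Lambda$. For this $c$, the map
\eqref{equ:transition} is zero when $p>0$ and $n\geq n_1$. Moreover
$H^0(\fm^n\cA)\subseteq\Lambda$ when $n\geq n_1+c$.

Fix $n\geq\max\{n_0,\,n_1+c,\,rc\}$. We construct, for
$i=r,r-1,\dots,0$, coherent subsheaves $\cJ_i$ which are stable under
left and right multiplication by $\Lambda$ and satisfy
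\[
  \fm^{n+rc}\cA\subseteq\cJ_i\subseteq\fm^{n+ic}\cA,\qquad
  \depth\cJ_i\geq r+1,\qquad H^p(\cJ_i)=0\ \text{ for }p>i.
\]
At each step we may push all sheaves forward along some $\varphi_N$.
This preserves the hypotheses and everything already arranged.

Start with $\cJ_r=\fm^{n+rc}\cA$. Given $\cJ_i$ with $i\geq1$, put
\[
  \cJ^+=\fm^{n+(i-1)c}\cA,\qquad \cB=\cJ^+/\cJ_i.
\]
The depth lemma gives $\depth\cB\geq r$. The map
$H^i(\cJ_i)\to H^i(\cJ^+)$ factors through a map
\eqref{equ:transition}, so it is zero. Therefore
$H^{i-1}(\cB)\to H^i(\cJ_i)$ is surjective.

After pushing forward, lemma \ref{lem:truncate}(1) gives a subsheaf
$\cH\subseteq\cB$. Let $\cJ_{i-1}$ be its preimage in $\cJ^+$. By its
definition $\cH$ is stable under all endomorphisms of $\cB$, so
$\cJ_{i-1}$ is stable under $\Lambda$ on both sides. It is the kernel
of $\cJ^+\to\cB/\cH$, so it has depth at least $r+1$. In the
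cohomology sequence of
\[
  0\longrightarrow\cJ_i\longrightarrow\cJ_{i-1}
  \longrightarrow\cH\longrightarrow0,
\]
the map $H^{i-1}(\cH)\to H^i(\cJ_i)$ is surjective and $H^p(\cH)=0$
for $p\geq i$. Hence $H^p(\cJ_{i-1})=0$ for $p\geq i$, and the
construction is complete.

Now let $\cB=\cA/\cJ_0$, and let $W$ be the image of $\Lambda$ in
$H^0(\cB)$. Push forward once more so that lemma
\ref{lem:truncate}(2) applies, and put
\[
  \cA'=\cO_P\Lambda+\cJ_0.
\]
Then $\cA'/\cJ_0\cong W\otimes_A\cO_P$ and $\depth\cA/\cA'\geq r$. It
follows that $\depth\cA'\geq r+1$, that $H^p(\cA')=0$ for $p>0$, and
that $H^0(\cA')=\Lambda+H^0(\cJ_0)=\Lambda$.

Finally, $\cA'$ is a subalgebra. Indeed, $\cJ_0$ is stable under
$\Lambda$, and the inequality $n\geq rc$ gives
\[
  \cJ_0\cJ_0\subseteq\fm^{2n}\cA\subseteq\fm^{n+rc}\cA\subseteq\cJ_0.
  \qedhere
\]
\end{proof}

For pairs on $\Spec A$, say that $(J',I')$ {\em refines} $(J,I)$ if,
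for some $e\geq1$, there are inclusions $J'\subseteq J^e$ and
$I'\subseteq I^e$ which are equalities off the closed point. This
relation is transitive, and it preserves the model over the punctured
spectrum.

\begin{Lemma}
\label{lem:local}
Let $(\Spec A,\Lambda)$ be unmixed, with $\fm\notin U_0$. A pair which
is good at all non-closed points has a refinement which is good
everywhere.
\end{Lemma}

\begin{proof}
Let $(J,I)$ be the pair and $(Y,\cA)$ its model. We have
$d=\dim A\geq2$; put $r=d-1$.

First we make the model Cohen--Macaulay. Replacing the pair by
$(\fm J,\fm I)$ makes $\fm\cO_Y$ invertible. Apply theorem
\ref{thm:Ces} to $\cO_Y\oplus\cA$. The resulting ideal $\cC$ is
trivial off the closed fibre. For $b\gg0$, the ideal
\[
  K=H^0(Y,\cC\cL^b)\subseteq H^0(Y,\cL^b)=J^b
\]
generates $\cC\cL^b$, and it agrees with $J^b$ off the closed point.
As $J^bI=I^{b+1}$, the pair $(KJ,KI)$ refines $(J,I)$. By observation
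(d), its model is the blow-up of $\cC$ with the strict transform of
$\cA$. So we can assume that $\cO_Y\oplus\cA$ is MCM, and that
$\fm\cO_Y$ is invertible.

Secondly we remove the cohomology. By observation (a), the closed
fibre of $Y$ has dimension $r$. Choose a homogeneous system of
parameters of $\cR(J)/\fm\cR(J)$, all of the same degree $a$, and lift
it to $J^a$. This defines a finite morphism $f\colon Y\to P=\PP^r_A$
with $f^*\cO(1)\cong\cL^a$. We will twice replace $f$ by a composite
$\varphi_Nf$, and $a$ by $Na$.

The sheaves $\fm^n\cA$ and $\fm^n\cO_Y$ are locally isomorphic to $\cA$
and $\cO_Y$, so they have depth at least $r+1$. The maps
$\Lambda\to H^0(\cA)$ and $A\to H^0(\cO_Y)$ are injective, since they
are bijective on $U_0$. Their cokernels and the higher cohomology
modules have finite length, by goodness at the non-closed points. So
lemma \ref{lem:pinch} applies to both $f_*\cA$ and $f_*\cO_Y$.

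Apply it first to $f_*\cA$, obtaining a subalgebra $\cA'$ which
contains some $\fm^mf_*\cA$. Apply it next to $f_*\cO_Y$ with $n_0=m$,
obtaining a subalgebra $\cO'$, and push $\cA'$ forward along the new
power map. Since
\[
  \cO'\subseteq\cO_P\cdot1+\fm^mf_*\cO_Y,
\]
we have $\cO'\cA'\subseteq\cA'$. Thus $\cA'$ is a coherent algebra on
$Y'=\Spec_P\cO'$. The morphism $Y\to Y'$ is finite and surjective, and
it identifies $(Y,\cA)$ with $(Y',\cA')$ off the closed fibre. As
$\dim Y'=d$, the depth bounds show that $\cO_{Y'}\oplus\cA'$ is MCM.
Also $\RG(\cO_{Y'})=A$ and $\RG(\cA')=\Lambda$.

Thirdly we check that $(Y',\cA')$ is the model of a refinement. Let
$\cL'$ be the pullback of $\cO_P(1)$ to $Y'$. It is ample and pulls
back to $\cL^a$ on $Y$. For $b\gg0$ we get inclusions, compatible with
products,
\begin{align*}
  J'=H^0(Y',\cL'^{\,b})&\subseteq H^0(Y,\cL^{ab})=J^{ab},\\
  I'=H^0(Y',\cA'\otimes\cL'^{\,b})&\subseteq
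     H^0(Y,\cA\otimes\cL^{ab})=I^{ab}.
\end{align*}
They are equalities off the closed point. Taking $b$ sufficiently
large and divisible, we also have for all $n\geq1$ that
\[
  H^0(Y',\cL'^{\,bn})=J'^{\,n},\qquad
  H^0(Y',\cA'\otimes\cL'^{\,bn})=J'^{\,n-1}I'.
\]
Since $\cA'$ is an algebra with global sections $\Lambda$, it follows
that $I'$ is a two-sided ideal with $J'\Lambda\subseteq I'$ and
$I'^{\,2}=J'I'$. So $(J',I')$ is a pair. It refines $(J,I)$ and has
model $(Y',\cA')$.
\end{proof}

\begin{Theorem}
\label{thm:Rees}
Let $(X,\Lambda)$ be unmixed. There is a pair $(J,I)$ with the
following properties.
\begin{enumerate}
\item The zero set of $J$ is $X\setminus U_0$.

\item The blow-up $\pi\colon Y\to X$ of $J$ is Cohen--Macaulay, $\cA$
is MCM, and
\[
  \R\pi_*\cL^n=J^n,\qquad \R\pi_*(\cA\otimes\cL^n)=I^n
  \qquad\text{for all }n\geq0.
\]

\item The Rees algebra $\cR(J)$ is Cohen--Macaulay, and $\cR(I)$ is
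MCM over it.
\end{enumerate}
\end{Theorem}

\begin{proof}
Pairs exist, for instance $(\cO_X,\Lambda)$. Since $X$ is noetherian,
we can choose a pair $(J,I)$ whose good locus $U$ is maximal. We claim
that $U=X$.

If not, let $x$ be a generic point of $X\setminus U$, let $Z$ be its
closure, and let $\iota\colon\Spec\cO_{X,x}\to X$ be the canonical
morphism. Lemma \ref{lem:local} gives an everywhere good pair
$(J',I')$ over $\cO_{X,x}$ and an integer $e$, such that
$J'\subseteq J_x^e$ and $I'\subseteq I_x^e$ have finite colength. Put
\[
  J_1=\Ker\bigl(J^e\to\iota_*(J_x^e/J')\bigr),\qquad
  I_1=\Ker\bigl(I^e\to\iota_*(I_x^e/I')\bigr).
\]
These are coherent two-sided ideals with $J_1\Lambda\subseteq I_1$.
They agree with $J^e$ and $I^e$ off $Z$, and their stalks at $x$ are
$J'$ and $I'$. The annihilator $\ft\subseteq\cO_X$ of $I_1^2/J_1I_1$
is therefore trivial off $Z$ and at $x$. The ideal
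$I_2=J_1\Lambda+\ft I_1$ satisfies
\[
  I_2^2=J_1I_2+\ft^2I_1^2=J_1I_2,
\]
because $\ft^2I_1^2\subseteq\ft J_1I_1\subseteq J_1I_2$. So
$(J_1,I_2)$ is a pair. It agrees with $(J^e,I^e)$ on $U$ and with
$(J',I')$ at $x$, so it is good on $U\cup\{x\}$. This contradiction
proves the claim.

If $J$ is trivial at a point, then the model equals $(X,\Lambda)$ near
that point, which therefore lies in $U_0$. This proves (1). By
goodness and Serre vanishing, (2) holds after replacing $(J,I)$ by
$(J^e,I^e)$ for any sufficiently large $e$. We make such a replacement;
(1) and (2) then persist under all further powers.

For (3), fix $x\in X$ and put $A=\cO_{X,x}$ and $d=\dim A$. Consider
\[
  S=\cR(J_x^e),\qquad M=\cR(J_x^e)\oplus\cR(I_x^e),\qquad
  \fM=\fm+S_+,
\]
and let $\cF$ be the pullback of $\cO_Y\oplus\cA$ to $Y_A$. There is a
distinguished triangle
\[
  \RG_{S_+}(M)\longrightarrow M\longrightarrow
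  \bigoplus_{n\in\ZZ}\RG(Y_A,\cF\otimes\cL^{en})\longrightarrow.
\]
By (2), the first term vanishes in graded degrees $n\geq0$. For $n<0$
we have $M_n=0$, and applying $\RG_{\fm}$ gives
\[
  H^p_{\fM}(M)_n\cong
  H^{p-1}_{\fm}\bigl(\RG(Y_A,\cF\otimes\cL^{en})\bigr).
\]
Since $\depth\cF\geq d$, lemma \ref{lem:vanishing} shows that for
$e\gg0$ this is zero whenever $p\leq d$ and $n<0$. As
$\dim S_{\fM}=d+1$, the module $M$ is then MCM at $\fM$.

It remains to choose $e$ independently of $x$. Let $V_e$ be the set of
$x$ for which $M$ is MCM at $\fM$. It is open, being the preimage of a
Cohen--Macaulay locus under the vertex section
$X\to\Spec\cR(J^e)$. Local cohomology commutes with passage to
Veronese submodules, so $V_e\subseteq V_{ee'}$ for all $e'\geq1$. The
$V_e$ cover $X$, hence $V_e=X$ for some $e$. A graded module which is
Cohen--Macaulay at the graded maximal ideal is Cohen--Macaulay
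\cite[2.1.27]{BH}, so $(J^e,I^e)$ satisfies (3).
\end{proof}

To turn this into embeddings we use projective cones.

\begin{Lemma}
\label{lem:cone}
Let $S$ be a commutative graded $\cO_X$-algebra with $S_0=\cO_X$,
generated by the coherent sheaf $S_1$. Let $T$ be a finite,
non-negatively graded $S$-algebra with $T_0=\Lambda$. Suppose that,
over each affine open subset of $X$, the modules $H^p_{S_+}(S)$ and
$H^p_{S_+}(T)$ vanish in positive degrees for all $p$. Adjoin a
variable $z$ of degree one. Then $\Proj S[z]$, with the algebra
associated to $T[z]$, is an envelope of $(X,\Lambda)$.
\end{Lemma}

\begin{proof}
The surjections $S[z]\to\cO_X[z]$ and $T[z]\to\Lambda[z]$ give the
section and the retraction. To compute the direct images, assume that
$X$ is affine and let $M$ be $S$ or $T$. Then
\[
  H^{p}_{(S_+,z)}(M[z])\cong
  H^{p-1}_{S_+}(M)\otimes_{\ZZ}z^{-1}\ZZ[z^{-1}],
\]
which vanishes in degree zero. So the sheaf associated to $M[z]$ has
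derived global sections $M[z]_0=M_0$.
\end{proof}

\begin{Theorem}
\label{thm:CM}
The following conditions on a noetherian scheme $X$ are equivalent.
\begin{enumerate}
\item $X$ is a closed subscheme of a Cohen--Macaulay scheme.
\item $X$ is CM-excellent and has a codimension function.
\item For each coherent algebra $\Lambda$ on $X$, there is an envelope
$(C,\cA)$ of $(X,\Lambda)$ with $C$ Cohen--Macaulay and $\cA$ MCM.
\end{enumerate}
\end{Theorem}

\begin{proof}
(3)$\Rightarrow$(1) is clear.

(1)$\Rightarrow$(2): A closed subscheme of a Cohen--Macaulay scheme $C$
is CM-excellent \cite[1.4]{Ces}, and $x\mapsto\dim\cO_{C,x}$ is a
codimension function on it.

(2)$\Rightarrow$(3): We first find an unmixed envelope. Let
$x_1,\dots,x_l$ be the associated points of $\cO_X\oplus\Lambda$.
Choose a codimension function $\delta$ with all $\delta(x_i)\geq0$,
and let $N$ be the largest $\delta(x_i)$. Write $\fm_i$ for the
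maximal ideal of $\cO_{X,x_i}$ and $\iota_i$ for the morphism
$\Spec\cO_{X,x_i}\to X$. For $\cM=\cO_X$ or $\cM=\Lambda$, define
two-sided ideals
\[
  \fk_j(\cM)=\Ker\Bigl(\cM\longrightarrow
  \prod_{\delta(x_i)\geq j}
  \iota_{i*}\bigl(\cM_{x_i}/\fm_i^a\cM_{x_i}\bigr)\Bigr).
\]
By the Artin--Rees lemma we can choose $a$ so large that
$\fm_i^a\cM_{x_i}$ contains no non-zero element killed by $\fm_i$, for
each $i$ and both $\cM$. Then $\fk_0$ has no associated points, so
\[
  0=\fk_0\subseteq\fk_1\subseteq\cdots\subseteq\fk_{N+1}=\cM.
\]
By construction, each associated point $x$ of $\fk_{j+1}/\fk_j$ has
$\delta(x)=j$. Moreover $\fk_j(\cO_X)\Lambda\subseteq\fk_j(\Lambda)$.

Let $S$ and $T$ be the graded algebras
\[
  \cM[t_1,\dots,t_N]/(\fk_1t_1,\dots,\fk_Nt_N)
\]
for $\cM=\cO_X$ and $\cM=\Lambda$, respectively. A monomial whose last
variable is $t_j$ has coefficients in $\cM/\fk_j$. Hence the images of
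the ideals $\fk_j[t_1,\dots,t_N]$ form a filtration with factors
\[
  (\fk_{j+1}/\fk_j)[t_1,\dots,t_j],\qquad 0\leq j\leq N.
\]
The local cohomology of these factors with respect to $S_+$ vanishes
in positive degrees. So lemma \ref{lem:cone} gives an envelope
$(X_1,\Lambda_1)$.

The sheaves $\cO_{X_1}$ and $\Lambda_1$ are filtered by the pullbacks
of the $\fk_{j+1}/\fk_j$ to linear subspaces
$\PP^j_X\subseteq\PP^N_X$. Thus each of their associated points is the
generic point of $\PP^j_{k(x)}$ for some $x$ with $\delta(x)=j$. The
codimension function \eqref{equ:delta} on $X_1$ vanishes at all these
points. It follows that they are generic points of $X_1$, and that
$X_1$ is locally equidimensional. So $(X_1,\Lambda_1)$ is unmixed.

Now apply theorem \ref{thm:Rees} to $(X_1,\Lambda_1)$. By part (2) of
that theorem, $\cR(J)$ and $\cR(I)$ satisfy the hypothesis of lemma
\ref{lem:cone}. By part (3), the resulting envelope
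$C=\Proj\cR(J)[z]$ is Cohen--Macaulay and its algebra is MCM.
\end{proof}

\begin{Theorem}
\label{thm:Gor}
Let $X$ be a connected noetherian scheme and let $D$ be in $\Db(X)$.
The following conditions are equivalent.
\begin{enumerate}
\item $D$ is a dualizing complex.

\item There is a closed immersion $s\colon X\to G$ into a Gorenstein
scheme of finite dimension such that $D$ is a shift of $s^!\cO_G$.

\item For each coherent algebra $\Lambda$ on $X$, there is an envelope
$(G,\Xi)$ of $(X,\Lambda)$ such that $G$ is Gorenstein of finite
dimension, $\Xi$ is symmetric, and $D$ is a shift of $s^!\cO_G$.
\end{enumerate}
\end{Theorem}

\begin{proof}
The implications (3)$\Rightarrow$(2)$\Rightarrow$(1) are clear, so
assume (1). Theorem \ref{thm:CM} gives an envelope $(C,\cA)$ with $C$
Cohen--Macaulay and $\cA$ MCM. Write $c\colon C\to X$ for the
projection. As $c_*\cO_C=\cO_X$, the scheme $C$ is connected. Hence
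$c^!D\cong\omega[n]$ for an MCM sheaf $\omega$ and an integer $n$.

Let $p\colon C'=\PP^1_C\to C$ be the projection and put $\cA'=p^*\cA$.
A constant section of $p$ makes $(C',\cA')$ an envelope of
$(X,\Lambda)$, say with section $s'$. The sheaf
\begin{equation}
\label{equ:omega}
  \omega'=(p^*\omega)(-1)\cong(p^!c^!D)(1)[-n-1]
\end{equation}
is a dualizing complex on $C'$. Write $(-)^\dagger$ for
$\sHom_{C'}(-,\omega')$, and form the trivial extensions
\[
  G=\Spec_{C'}(\cO_{C'}\ltimes\omega'),\qquad
  \Xi=\cA'\ltimes\cA'^{\,\dagger}.
\]
There are a finite morphism $q\colon G\to C'$ and a closed immersion
$j\colon C'\to G$ with $qj=\mathrm{id}$. We regard $\Xi$ as an algebra
on $G$ through $j$, and put $s=js'$.

Both $\omega'$ and $\cA'^{\,\dagger}$ have the form $(p^*\cM)(-1)$, so
$\R p_*$ annihilates them. Hence $(G,\Xi)$ is an envelope of
$(X,\Lambda)$.

The sheaf $\Xi$ is MCM, and it carries the pairing
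\[
  \bigl\langle(a,\alpha),(b,\beta)\bigr\rangle=\alpha(b)+\beta(a)
\]
with values in $\omega'$. This pairing is symmetric and associative,
and it is perfect because $\cA'\cong\cA'^{\,\dagger\dagger}$. So
$\Xi\cong\Xi^\dagger$ as bimodules. The same argument with $\cO_{C'}$
in place of $\cA'$ gives $\cO_G\cong q^!\omega'$. Thus $\cO_G$ is
dualizing, and $G$ is Gorenstein of finite dimension. By adjunction,
$\sHom_G(\Xi,\cO_G)\cong\Xi^\dagger\cong\Xi$, so $\Xi$ is symmetric.

Finally, $s'^*\cO(1)$ is trivial and $cps'=\mathrm{id}$. So
\eqref{equ:omega} gives
\[
  s^!\cO_G\cong s'^{\,!}j^!q^!\omega'\cong s'^{\,!}\omega'
  \cong D[-n-1].\qedhere
\]
\end{proof}

\begin{Corollary}
\label{cor:Sharp}
A noetherian scheme $X$ has a dualizing complex exactly when it is a
closed subscheme of a Gorenstein scheme $G$ of finite dimension. In
that case $G$ can be chosen projective over $X$. In particular, every
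proper scheme over a field is a closed subscheme of a proper
Gorenstein scheme.
\end{Corollary}

\begin{proof}
Apply theorem \ref{thm:Gor} to each connected component.
\end{proof}

\begin{Corollary}
\label{cor:Noether}
Let $A$ be a commutative noetherian ring with a dualizing complex, and
let $\Lambda$ be a module-finite $A$-algebra. There are a finitely
generated commutative Gorenstein $A$-algebra $B$, a symmetric
module-finite $B$-algebra $\Xi$, and homomorphisms of $A$-algebras
\[
  \Lambda\longrightarrow\Xi\longrightarrow\Lambda
\]
whose composite is the identity. In particular, $\Lambda$ is a quotient
of a noetherian ring with finite self-injective dimension on both
sides.
\end{Corollary}

\begin{proof}
We can assume that $X=\Spec A$ is connected. Take the envelope from
theorem \ref{thm:Gor}(3) and an ample line bundle $\cL$ on $G$.
Twisting by a line bundle from $X$, we can make $s^*\cL$ trivial. For
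$n\gg0$, a trivializing section of $s^*\cL^n$ lifts to a section of
$\cL^n$. The locus where this lift does not vanish is an affine open
set $\Spec B$ containing $s(X)$. Restrict the algebra to this set.

Since $\R\Hom_B(\Xi,B)\cong\Xi$ as bimodules, adjunction gives
$\Ext^i_\Xi(M,\Xi)\cong\Ext^i_B(M,B)$ for each left or right
$\Xi$-module $M$. This vanishes for $i>\dim B$.
\end{proof}

\begin{Remark}
\label{rmk:scope}
One cannot replace ``Gorenstein'' by ``regular'' in corollary
\ref{cor:Sharp}, even over $\mathbb C$. There are complete normal
surfaces $X$ with trivial Picard group \cite{Sch}. Suppose that such
an $X$ is closed in a connected regular scheme $G$, and let $x\in X$.
The divisor of poles of an element $u\in\cO_{G,x}$ is Cartier and does
not contain $X$. Its restriction to $X$ is effective with trivial
class, hence empty. So $u|_X$ is constant, which contradicts the
surjectivity of $\cO_{G,x}\to\cO_{X,x}$.

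On the noncommutative side, the proof uses finiteness over the centre
in an essential way. It does not decide whether all noetherian
algebras with dualizing complexes are quotients of Gorenstein ones.
\end{Remark}

\noindent
{\bf Acknowledgements. } The starting point was \cite{Jor}. Its DG
construction was carried over to noncommutative rings by Shaul
\cite{Shaul} and to DG rings by Nason \cite{Nason}. The trivial
extension in the proof of theorem \ref{thm:Gor} is that of Foxby
\cite{Foxby} and Reiten \cite{Reiten}. For its use with graded
noncommutative Cohen--Macaulay algebras, see \cite{JZ}.

The closest earlier work is Kawasaki's. For commutative rings, he
constructed Cohen--Macaulay Rees algebras and characterized the
quotients of Gorenstein and of Cohen--Macaulay rings \cite{Kaw02,
Kaw08}. The plan of passing from a Rees algebra to a Gorenstein ring
is his. What theorem \ref{thm:Rees} adds is an arbitrary base scheme,
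the exact zero set, and noncommutative coefficients. When the
non-Cohen--Macaulay locus is a finite set of closed points, the
commutative statement goes back to work of Brodmann, Goto, Schenzel
and Yamagishi.

\v{C}esnavi\v{c}ius \cite{Ces} obtained Macaulayfications which
preserve the Cohen--Macaulay locus, without control of their direct
images. The noetherian induction in theorem \ref{thm:Rees} follows the
pattern of his. Normal Macaulayfication, a refinement in a different
direction, is the subject of \cite{MacB}.

The link between Cohen--Macaulay Rees algebras and the vanishing of
higher direct images is due to Lipman \cite{Lip}. Lemma
\ref{lem:truncate} was suggested by Goto's description of maximal
Buchsbaum modules over a regular local ring as sums of syzygies of the
residue field \cite{Goto}.

\end{document}
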